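\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bG}{\mathbb G}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
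\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\vd}{\mathrm d}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\grad}{grad}

\title[Dynamics of excited vortices]{Dynamics of excited vortices \\ for the Abelian Higgs model in dimension 1+2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Abelian Higgs model on the plane, at or near critical coupling. Its static $N$-vortex solutions form a Riemannian manifold. At critical coupling, solutions launched tangentially to it at a small speed $\eps$ are known to follow its geodesics for times of order $1/\eps$. We remove the tangency assumption and only require that the energy exceed the Bogomolny bound by $O(\eps^2)$. Internal vibrations and radiation may then carry as much energy as the motion of the vortices.

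Our first main result is the law of motion in the limit $\eps\to0$. The excited bound states of the operator $-\Delta+|\phi|^2$ exert an explicit force, and radiation exerts none. We then prove that the actions of these bound states are conserved away from level crossings and three-wave resonances. This justifies the potential predicted in the physics literature and describes the passage through a spectral wall. Finally, we compute the limit from the initial data. As an application, we obtain solutions in which two critically coupled vortices scatter at right angles any prescribed number of times.

The proofs rely on momenta and actions defined by linearizing at the solution itself, which resemble the localized momenta used by Jendrej and Lawrie for kink clusters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
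We study the Abelian Higgs model in dimension $1+2$, in the temporal gauge. The unknown is a pair $\Phi=(\phi,a)$ of complex functions of $(t,x)\in\bR\times\bR^2$, where $\phi$ is the Higgs field and $a=A_1+iA_2$ is the gauge potential. We write
\begin{gather*}
D_k=\partial_k-iA_k,\qquad \partial_\pm=\partial_1\pm i\partial_2,\qquad D_\pm=D_1\pm iD_2,\\
B=\partial_1A_2-\partial_2A_1,\qquad W=\tfrac12(1-|\phi|^2).
\end{gather*}
For a coupling constant $\lambda>0$, the conserved energy is
\[
E_\lambda=\frac12\int_{\bR^2}\big(|\partial_t\Phi|^2+|D_1\phi|^2+|D_2\phi|^2+B^2+\lambda W^2\big)\ud x .
\]
The equations of motion and the Gauss law are
\begin{equation}\label{eq:ah}
\begin{gathered}
\partial_t^2\phi=(D_1^2+D_2^2)\phi+\lambda W\phi,\qquad
\partial_t^2a=i\partial_+B+\Im(\bar\phi D_1\phi)+i\Im(\bar\phi D_2\phi),\\
\partial_t(\partial_1A_1+\partial_2A_2)=\Im(\bar\phi\,\partial_t\phi).
\end{gathered}
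\end{equation}

The value $\lambda=1$ is called \emph{critical}. Its static theory is governed by the Bogomolny map and by a complex-linear operator built from the differential of this map,
\begin{equation}\label{eq:BD}
\cB(\Phi)=(D_+\phi,\ B-W),\qquad
\cD_\Phi\psi=\big(D_+\psi_1-i\phi\psi_2,\ -i\partial_-\psi_2+\bar\phi\psi_1\big).
\end{equation}
We have $\vd\cB(\Phi)\psi=((\cD_\Phi\psi)_1,\Re(\cD_\Phi\psi)_2)$, and the Gauss law says that $(\cD_\Phi\partial_t\Phi)_2$ is real.

Fix $N\geq1$. A \emph{vortex solution} is a finite-energy zero of $\cB$ with flux $\int B=2\pi N$. We use the following classical facts, see \cite{JT,Weinberg,Samols,Stuart,Palvelev08}.
\begin{itemize}
\item Modulo gauge transformations, vortex solutions are in bijection with the unordered $N$-tuples $\{z_1,\dots,z_N\}$ of zeros of $\phi$. In a suitable gauge they are smooth and bounded, with bounded derivatives. We have $|\phi|<1$, and $W$, $D_k\phi$ decay exponentially.
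\item The quotient $\cM_N$ is a smooth manifold, whose coordinates are the coefficients of $\prod_k(z-z_k)$. The function $W\in L^2\cap L^\infty$ depends smoothly on $q\in\cM_N$.
\item The kernel of $\cD_\Phi$ has complex dimension $N$ and is identified with $T_q\cM_N$. The $L^2$ product makes $\cM_N$ a Riemannian manifold.
\item A curve $q(\tau)$ has a \emph{horizontal lift} $\Psi(\tau)$, determined by $\Psi(0)$ and by $\Psi'\in\ker\cD_\Psi$. Its covariant acceleration $\nabla_\tau q'$ is the orthogonal projection of $\Psi''$ on $\ker\cD_\Psi$.
\end{itemize}

We fix a smooth bounded vortex solution $\Phi_*$ as above, with class $q_*$, and work in the affine space $\cC=\Phi_*+H^1(\bR^2;\bC^2)$. On this space the Bogomolny identity reads
\begin{equation}\label{eq:bogom}
E_\lambda=\pi N+\tfrac12\|\partial_t\Phi\|_{L^2}^2+\tfrac12\|\cB(\Phi)\|_{L^2}^2+(\lambda-1)V(\Phi),\qquad V=\frac12\int W^2\ud x .
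\end{equation}
By a solution of \eqref{eq:ah} we mean one with $(\Phi-\Phi_*,\partial_t\Phi)\in C(\bR;H^2\times H^1)$. Data of this regularity which satisfy the Gauss law generate a global solution \cite{BM}. No bound on these higher norms will be used.

Manton \cite{Manton} proposed that slow solitons move along the geodesics of their moduli space. For vortices this was proved, on time intervals of length of order $1/\eps$, by Stuart \cite{Stuart} for $N=2$ and by Palvelev \cite{Palvelev11} for all $N$. Stuart also treats $\lambda=1+\mu\eps^2$, in which case the potential $\mu V$ is added. In these theorems the data are within $O(\eps^2)$ of a tangent vector of length $O(\eps)$. The motion of the vortices thus has energy of order $\eps^2$, and the other degrees of freedom have energy $O(\eps^4)$. A general perturbation of $\Phi_*$ of size $\eps$ puts energy of order $\eps^2$ in all of them. The purpose of this paper is to determine how the vortices move in that case.

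\subsection{The notion of a shape mode}
For $q\in\cM_N$, consider the Schr\"odinger operator
\[
L_q=-\Delta+|\phi|^2\qquad\text{on }L^2(\bR^2).
\]
Its essential spectrum is $[1,\infty)$. It has finitely many eigenvalues below $1$, and at least one. The corresponding real eigenfunctions are called \emph{shape modes}. Let $\omega_j(q)^2$, for $j\geq1$, be the min-max values of $L_q$, so that
\[
0<\omega_1(q)<\omega_2(q)\leq\omega_3(q)\leq\dots\leq1
\]
and $\omega_j(q)=1$ for all large $j$. We denote by $\Lambda(q)$ the finite set $\{\omega_j(q):j\geq1\}$, which contains $1$.

\begin{definition}
A frequency $\omega\in\Lambda(q)$ is \emph{resonant} if $\omega=\omega'+\omega''$ or $\omega=\omega'-\omega''$ for some $\omega',\omega''\in\Lambda(q)$. The mode $j$ is \emph{regular} at $q$ if $\omega_j(q)<1$, the eigenvalue $\omega_j(q)^2$ is simple, and $\omega_j(q)$ is not resonant.
\end{definition}

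Regularity is an open condition on $q$. Where $\omega_j^2<1$ is a simple eigenvalue with normalized eigenfunction $g_j$, the function $\omega_j$ is smooth, and
\begin{equation}\label{eq:domega}
\vd\omega_j(w)=\frac1{\omega_j}\int g_j^2\,\Re(\bar\phi w_1)\ud x\qquad\text{for }w\in\ker\cD_\Phi .
\end{equation}
The following fact is proved in Section~\ref{sec:proofs}.

\begin{proposition}\label{prop:half}
If $N\leq3$, then $\omega_1>\frac12$ on $\cM_N$. In particular no frequency is resonant, and the mode $1$ is regular everywhere.
\end{proposition}

\subsection{Main results}
Fix $\mu\in\bR$. The critical case is $\mu=0$. Our first result requires only an energy bound and the convergence of the initial configuration.

\begin{mainthm}[Law of motion]\label{thm:law}
Let $\eps_m\to0^+$, and let $\Phi_m$ be solutions of \eqref{eq:ah} with $\lambda=1+\mu\eps_m^2$ such that
\begin{equation}\label{eq:hyp}
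\|\Phi_m(0)-\Phi_*\|_{L^2}\to0,\qquad E_\lambda(\Phi_m)\leq\pi N+C\eps_m^2 .
\end{equation}
After extraction of a subsequence, there is a $C^{1,1}$ curve $q:[0,\infty)\to\cM_N$ whose horizontal lift $\Psi$ starting at $\Phi_*$ satisfies
\begin{equation}\label{eq:conv}
\lim_{m\to\infty}\ \sup_{0\leq\tau\leq T}\|\Phi_m(\tau/\eps_m)-\Psi(\tau)\|_{L^2}=0\qquad\text{for all }T>0.
\end{equation}
For almost every $\tau$, there are orthonormal real functions $g_j$ with $L_{q(\tau)}g_j=\omega_j^2g_j$, and numbers $I_j(\tau)\geq0$, such that
\begin{equation}\label{eq:law}
\la\nabla_\tau q',w\ra=-\mu\,\vd V(w)-\sum_j\frac{I_j(\tau)}{\omega_j}\int g_j^2\,\Re(\bar\phi w_1)\ud x\qquad\text{for all }w\in T_{q(\tau)}\cM_N .
\end{equation}
Here $\phi$ is the first component of $\Psi(\tau)$, and $\omega_j=\omega_j(q(\tau))$.
\end{mainthm}

The numbers $I_j$, called the \emph{actions}, are defined in \eqref{eq:Idef}. The product $\eps_m^2I_j\omega_j$ is the local time average of the energy stored in the mode $j$. The sum in \eqref{eq:law} includes the eigenfunctions of $L_q$ with eigenvalue $1$, if there are any. The continuous spectrum does not contribute, however much of the energy it carries.

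\begin{mainthm}[Conservation of the actions]\label{thm:action}
In the setting of Theorem~\ref{thm:law}, let $0<\alpha_1<\alpha_2<1$, and let $\cT\subset[0,\infty)$ be an interval on which $\alpha_1,\alpha_2\notin\Lambda(q(\tau))$. Assume that, for almost every $\tau\in\cT$, no frequency in $\Lambda(q(\tau))\cap(\alpha_1,\alpha_2)$ is resonant. Then
\[
\sum_{j\,:\,\alpha_1<\omega_j(q(\tau))<\alpha_2}I_j(\tau)
\]
is almost everywhere equal to a constant on $\cT$.
\end{mainthm}

\begin{maincor}[Effective potential and spectral walls]\label{cor:wall}
In the setting of Theorem~\ref{thm:law}, suppose that on an interval $\cT$ all the eigenvalues of $L_{q(\tau)}$ below $1$ are simple. Suppose also that, for almost every $\tau\in\cT$, no frequency is resonant and $1$ is not an eigenvalue of $L_{q(\tau)}$. Then
\begin{equation}\label{eq:wall}
\nabla_\tau q'=-\mu\grad V-\sum_{j\,:\,\omega_j(q)<1}I_j\grad\omega_j\qquad\text{a.e. on }\cT,
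\end{equation}
and each $I_j$ is constant on every connected component of $\{\tau\in\cT:\omega_j(q(\tau))<1\}$.
\end{maincor}

The locus where a frequency reaches $1$ is known as a \emph{spectral wall} \cite{AORW,AMRW}. By Corollary~\ref{cor:wall}, an excited mode acts as a potential barrier $I_j\omega_j$ up to the wall. If the vortices cross the wall, their velocity is continuous and the force due to that mode is switched off.

Our next result computes the limit from the data. Let $(\eta,\dot\eta)\in H^1\times L^2$, and consider solutions $\Phi_\eps$ of \eqref{eq:ah}, with $\lambda=1+\mu\eps^2$, such that
\begin{equation}\label{eq:data}
\big(\Phi_\eps(0),\partial_t\Phi_\eps(0)\big)=(\Phi_*,0)+\eps(\eta,\dot\eta)+o(\eps)\qquad\text{in }H^1\times L^2 .
\end{equation}
Write $\cD_*=\cD_{\Phi_*}$, and set $\beta=\vd\cB(\Phi_*)\eta$ and $\dot\beta=\cD_*\dot\eta$. For the shape modes $g_j$ at $q_*$, define
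\begin{equation}\label{eq:I0}
I_j^*=\frac{\la\beta_2,g_j\ra^2}{2\omega_j(q_*)}+\frac{\la\dot\beta_2,g_j\ra^2}{2\omega_j(q_*)^3},\qquad S=\{j:I_j^*>0\}.
\end{equation}
We assume that the eigenfunctions at the threshold are not excited:
\begin{equation}\label{eq:thr}
\beta\ \text{ and }\ \dot\beta\ \text{ are orthogonal to }\ \ker(\cD_*\cD_*^*-1).
\end{equation}
This amounts to finitely many linear conditions, see Remark~\ref{rem:AC}. The component of $(\eta,\dot\eta)$ in the continuous spectrum is unrestricted.

\begin{mainthm}[Convergence for prescribed data]\label{thm:conv}
Assume \eqref{eq:data} and \eqref{eq:thr}. Let $q:[0,T]\to\cM_N$ be a solution of
\begin{equation}\label{eq:ode}
\nabla_\tau q'=-\grad\Big(\mu V+\sum_{j\in S}I_j^*\omega_j\Big),\qquad q(0)=q_*,
\end{equation}
where $q'(0)$ is the projection of $\dot\eta$ on $\ker\cD_*$. Assume that every mode $j\in S$ is regular at $q(\tau)$ for all $\tau\in[0,T]$. Then the horizontal lift $\Psi$ of $q$ starting at $\Phi_*$ satisfies
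\[
\lim_{\eps\to0}\ \sup_{0\leq\tau\leq T}\|\Phi_\eps(\tau/\eps)-\Psi(\tau)\|_{L^2}=0 .
\]
If $S=\emptyset$, or if $N\leq3$ and $S=\{1\}$, then \eqref{eq:ode} has a global solution and the conclusion holds for every $T>0$.
\end{mainthm}

Nothing is assumed about the modes outside $S$. They may cross, resonate, or emerge from the continuous spectrum. The case $S=\emptyset$ shows that Manton's approximation survives radiation whose energy is comparable to the kinetic energy of the vortices. The next statement shows that it does not survive a shape mode. For $N=2$ and $c\in\bR$, let $\phi_c$ be the Higgs field of the vortex solution whose zeros are the roots of $z^2=c$.

\begin{maincor}[Repeated collisions]\label{cor:bounce}
Let $N=2$ and $\lambda=1$, and let $\Phi_*$ have a double zero at the origin. For every $d>0$ there exist $\dot\eta\in H^1$ and a smooth periodic function $c(\tau)$, with simple zeros and $\max c=-\min c\geq d^2$, with the following property. The solution of \eqref{eq:ah} with data $(\Phi_*,\eps\dot\eta)$ satisfies
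\[
\lim_{\eps\to0}\ \sup_{0\leq\tau\leq T}\big\||\phi_\eps(\tau/\eps)|-|\phi_{c(\tau)}|\big\|_{L^2}=0\qquad\text{for all }T>0 .
\]
\end{maincor}

Thus the two vortices separate along one axis to a distance at least $2d$, come back, collide, and separate along the perpendicular axis. They do so as many times as we wish if $\eps$ is small. The geodesic with the same initial velocity passes through $c=0$ only once.

\subsection{Structure of the paper and main ideas}
Our definition of the momentum resembles an idea from the classification of kink clusters by Jendrej and Lawrie \cite{JL}, who trace it to \cite{Jendrej,RaSz}. In their problem, as in ours, the energy bounds the remainder only by the size of the velocities. Terms quadratic in the remainder are then a priori as large as the force. They define the momentum of a kink by pairing the time derivative of the field with a localized translation of the \emph{field itself}, rather than of the static kink. With this choice the quadratic terms become negligible, and Newton's law follows from energy bounds alone.

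Overlapping vortices cannot be moved separately by localized translations. The substitute is the kernel of $\cD_{\Phi(t)}$, evaluated at the solution itself. In Section~\ref{sec:dirac} we write \eqref{eq:ah} as an exact Dirac equation for the pair $(\partial_t\Phi,\cB(\Phi))$. We show that the spectral projections of this Dirac operator are Lipschitz functions of $\Phi$ in the $L^2$ norm. In Section~\ref{sec:mod} we use them to define the momentum and the actions. The derivatives of these quantities are quadratic and cubic forms which are \emph{weakly continuous}. Unlike in \cite{JL}, these forms are not negligible, but radiation does not contribute to them.

In Section~\ref{sec:average} we describe the fast oscillations by a Young measure, which is invariant under the linear flow and therefore carried by eigenvectors. Computing two averages gives Theorems~\ref{thm:law} and~\ref{thm:action}. Section~\ref{sec:rad} shows that the radiation contained in the data \eqref{eq:data} leaves and does not return on the time scale $1/\eps$. In Section~\ref{sec:proofs} we deduce that no energy is left to excite new modes, which gives Theorem~\ref{thm:conv}.

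\subsection{Further discussion and related results}
The problem solved here comes from recent work in physics. The reduction of the vibrations of a vortex solution to the operator $L_q$, by a supersymmetric factorization, is found in \cite{AGM,AGMM}. Krusch, Rees and Winyard \cite{KRW24,KRW26} observed numerically that excited vortices leave the geodesics and may collide many times. Alonso Izquierdo, Manton, Mateos Guilarte and Wereszczy\'nski \cite{AMMW} obtained geodesic motion modified by a potential from a finite-dimensional model for two vortices. See \cite{ABW} for three and four vortices, and \cite{AMRW} for spectral walls. These works rely on truncations and on simulations. We are not aware of an earlier derivation from the field equations.

For mechanical systems with finitely many degrees of freedom, the potential created by fast normal oscillations goes back to Rubin and Ungar \cite{RU} and Takens \cite{Takens}. Our use of weak limits is related to Bornemann's method \cite{Bornemann}. Three features of \eqref{eq:ah} are absent from that setting. There is a continuous spectrum, into which eigenvalues can disappear. There are eigenvalues at its threshold for every $q$ when $N\geq2$. The oscillations are bounded only in the energy space.

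Among other rigorous results on \eqref{eq:ah}, we mention the effective dynamics of widely separated vortices by Gustafson and Sigal \cite{GS}, and the extension of \cite{Stuart} to dimension $1+3$ by Geevechi \cite{Geevechi}. L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS} proved the asymptotic stability of the degree-one vortex under equivariant perturbations.

Our results concern bounded intervals of the slow time $\tau=\eps t$, and give no rate of convergence. They do not say how the action is shared at a level crossing, which need not be determined by the limiting data even in finite dimensions \cite{Takens}. They also do not determine the action of a mode which emerges after an excited mode has crossed a wall. See \cite{CJKN} for a linear version of that question.

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p(\bR^2)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\la X,Y\ra=\Re\int X\cdot\overline Y\ud x$. A prime on a function of $\tau$ denotes its derivative. Implicit constants may depend on $N$, $\mu$, the constant in \eqref{eq:hyp} and the length of the slow time interval, but not on $m$. We set $\cH=L^2(\bR^2;\bC^2)\times L^2(\bR^2;\bC^2)$.

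\section{Vortices and the associated Dirac operator}\label{sec:dirac}

\subsection{First-order form of the equations}
The adjoint of $\cD_\Phi$ is
\[
\cD_\Phi^*f=\big(-D_-f_1+\phi f_2,\ i\bar\phi f_1-i\partial_+f_2\big).
\]
The operator $\cD_\Phi$ is a real-affine function of $\Phi$. More precisely,
\[
\cD_{\Phi+\eta}=\cD_\Phi+M_\eta,\qquad M_\eta\psi=(-i\eta_2\psi_1-i\eta_1\psi_2,\ \bar\eta_1\psi_1).
\]
We note the symmetry
\begin{equation}\label{eq:sym}
\la M_\eta\psi,f\ra=\la M_\psi\eta,f\ra\qquad\text{if $f_2$ is real}.
\end{equation}
Define
\[
\bD_\Phi=\begin{pmatrix}0&\cD_\Phi^*\\ \cD_\Phi&0\end{pmatrix},\qquad
\bM_\eta=\begin{pmatrix}0&M_\eta^*\\ M_\eta&0\end{pmatrix},\qquad Z(\Phi)=\big((W\phi,0),0\big)\in\cH .
\]
Since $\cB_2$ is real, $\cD_\Phi^*\cB(\Phi)$ is the $L^2$ gradient of $\frac12\|\cB(\Phi)\|^2$. By \eqref{eq:bogom}, a solution of \eqref{eq:ah} therefore satisfies $\partial_t^2\Phi=-\cD_\Phi^*\cB(\Phi)+(\lambda-1)(W\phi,0)$. The Gauss law gives $\partial_t\cB(\Phi)=\cD_\Phi\partial_t\Phi$. Hence
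\begin{equation}\label{eq:dirac}
\partial_t\Xi=i\bD_\Phi\Xi+(\lambda-1)Z(\Phi),\qquad \Xi=\big(\partial_t\Phi,\ i\cB(\Phi)\big).
\end{equation}

Integration by parts gives $\|D_\pm u\|^2=\|D_1u\|^2+\|D_2u\|^2\mp\int B|u|^2$. In the expansion of $\|\cD_\Phi^*f\|^2$, the cross terms add up to $2\la f_1,D_+(\phi f_2)-\phi\,\partial_+f_2\ra$. Using also $2B+|\phi|^2=1+2\cB_2$, we obtain for all $\Phi\in\cC$ and $f\in H^1$
\begin{equation}\label{eq:weitz}
\|\cD_\Phi^*f\|^2=\|D_+f_1\|^2+\|f_1\|^2+\|\nabla f_2\|^2+\|\phi f_2\|^2+2\int\cB_2|f_1|^2\ud x+2\la f_1,\cB_1f_2\ra .
\end{equation}
We let $\nabla_\Phi$ act as $(D_1,D_2)$ on the first component of each pair, and as $\nabla$ on the second.

\begin{lemma}\label{lem:unif}
There exist $\delta_0\in(0,1)$ and $c_0\in(0,\frac12)$ such that the following holds, with uniform constants, on the set $\cC_0=\{\Phi\in\cC:\|\cB(\Phi)\|<\delta_0\}$. The operator $\bD_\Phi$ is self-adjoint on $\cH$ with domain $H^1$, and
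\begin{gather}
\|\nabla_\Phi X\|+\|X\|_p\lesssim_p\|\bD_\Phi X\|+\|X\|\qquad(2\leq p<\infty),\label{eq:ell}\\
\|\cD_\Phi^*f\|\geq2c_0\|f\| .\label{eq:gap}
\end{gather}
Moreover, $W$ and $Z(\Phi)$ are bounded in $L^2$, and they are uniformly continuous functions of $\Phi\in\cC_0$ for the $L^2$ distance.
\end{lemma}

\begin{proof}
The operator $\bD_{\Phi_*}$ is a bounded perturbation of a symmetric elliptic operator with constant coefficients. The coefficients of $\bM_{\Phi-\Phi_*}$ are in $L^4$, so this operator has relative bound zero. This gives self-adjointness.

By \eqref{eq:bogom}, the functions $D_k\phi$, $B$ and $W$ are bounded in $L^2$. The function $h=|\phi|-1$ satisfies $|h|\leq2|W|$ and $|\partial_kh|\leq|D_k\phi|$. It is thus bounded in $H^1$, and in $L^p$ for all $p\in[2,\infty)$. The formula for $\|D_\pm u\|^2$ gives
\[
\|\nabla_\Phi X\|^2\lesssim\|\bD_\Phi X\|^2+\|X\|^2+\big(\|B\|+\|h\|_4^2\big)\|X\|_4^2 .
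\]
By the diamagnetic and Gagliardo--Nirenberg inequalities, $\|X\|_4^2\lesssim\|X\|\,\|\nabla_\Phi X\|$. We deduce the bound on $\nabla_\Phi X$, and then \eqref{eq:ell} by Sobolev's inequality for $|X|$.

Next, we have
\[
\|f_2\|^2=\|\phi f_2\|^2+2\int W|f_2|^2\ud x\leq\|\phi f_2\|^2+C\|f_2\|\,\|\nabla f_2\| .
\]
Hence the first four terms on the right side of \eqref{eq:weitz} control $\|f\|^2$. By \eqref{eq:ell}, the last two are $O(\delta_0(\|\cD_\Phi^*f\|^2+\|f\|^2))$. This proves \eqref{eq:gap} for small $\delta_0$.

Finally, $|W\phi|\lesssim|h|+|h|^3$. For two configurations, the differences of $W$ and of $W\phi$ are bounded pointwise by $C(1+h^2+\wt h^2)|\phi-\wt\phi|$. Since $|\phi-\wt\phi|\leq2+|h|+|\wt h|$, H\"older's inequality bounds the $L^2$ norm of this function by $C\|\phi-\wt\phi\|+C\|\phi-\wt\phi\|^{1/2}$.
\end{proof}

By \eqref{eq:gap}, the only point of the spectrum of $\bD_\Phi$ in $(-2c_0,2c_0)$ is $0$. The projection on the kernel is $\bP_\Phi=P_\Phi\oplus0$, where $P_\Phi$ is the orthogonal projection on $\ker\cD_\Phi$.

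\subsection{The spectrum at a vortex solution}

\begin{lemma}\label{lem:spec}
Let $\Phi$ be a vortex solution with class $q$.
\begin{enumerate}[(i)]
\item We have $\cD_\Phi\cD_\Phi^*=\operatorname{diag}(1+D_+^*D_+,\ L_q)$. If $\cD_\Phi\cD_\Phi^*f=\omega^2f$ with $\omega>0$ and $f\neq0$, then $\omega\in\Lambda(q)$ and $D_+f_1=0$. If $\omega<1$, then $f_1=0$.
\item The non-zero eigenvalues of $\bD_\Phi$ are the numbers $\pm\omega$ with $\omega$ as in (i), and the eigenvectors are $(\cD_\Phi^*f,\pm\omega f)$. The spectrum in $(-1,1)$ consists of finitely many eigenvalues of finite multiplicity.
\item If $w\in\ker\cD_\Phi$, $f\in H^1$ and $D_+f_1=0$, then
\begin{equation}\label{eq:HF}
\la M_w\cD_\Phi^*f,f\ra=k_w(f),\qquad\text{where }\ k_w(f)=\int|f_2|^2\,\Re(\bar\phi w_1)\ud x .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (i) is \eqref{eq:weitz} with $\cB=0$. We use the known fact that a Schr\"odinger operator on the plane has no positive eigenvalue if its potential and magnetic field are smooth and exponentially decaying. See \cite{Kato} for the case without a magnetic field, and \cite{IU,AHK} for the general case. It applies to $L_q-1$ and to $D_+^*D_+=-D_1^2-D_2^2-B$. Since $D_+^*D_+\geq0$, part (i) follows. Part (ii) is a consequence of (i) and of the block form of $\bD_\Phi$.

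The left side of \eqref{eq:HF} is the derivative at $s=0$ of $\frac12\|\cD_{\Phi+sw}^*f\|^2$. We differentiate \eqref{eq:weitz}. The last two terms do not contribute, because $\cB(\Phi+sw)=O(s^2)$. The first does not contribute, because $D_+f_1=0$. The only remaining term is the derivative of $\frac12\|(\phi+sw_1)f_2\|^2$.
\end{proof}

\begin{remark}\label{rem:AC}
The solutions in $L^2$ of $D_+f_1=0$ are the Aharonov--Casher modes \cite{AC}, which form a complex space of dimension $N-1$. They are eigenfunctions at the threshold for every $q$, and \eqref{eq:HF} shows that they exert no force. The kernel of $L_q-1$ is finite-dimensional, because $-\Delta-4W$ is negative definite on it and has finitely many negative eigenvalues. Thus \eqref{eq:thr} has finite codimension.
\end{remark}

\subsection{Functions of the Dirac operator}
Let $R_\Phi(z)=(\bD_\Phi-z)^{-1}$, where $|z|\leq1$ and $z$ is at distance at least $\delta$ from the spectrum. By \eqref{eq:ell} and duality, $R_\Phi(z)$ maps $L^2$ to $L^p$ for $2\leq p<\infty$, and $L^{4/3}$ to $L^2$, with bounds depending on $\delta$ and $p$. We also have $\|\bM_\eta X\|_{4/3}\lesssim\|\eta\|\,\|X\|_4$. For $\Phi,\wt\Phi\in\cC_0$ satisfying the distance condition, the identity $R_\Phi-R_{\wt\Phi}=-R_\Phi\bM_{\Phi-\wt\Phi}R_{\wt\Phi}$ gives
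\begin{equation}\label{eq:res}
\|R_\Phi(z)-R_{\wt\Phi}(z)\|_{L^2\to L^2}\lesssim_\delta\|\Phi-\wt\Phi\|,\qquad
\|R_\Phi(z)-R_{\wt\Phi}(z)\|_{L^2\to L^4}\lesssim_\delta\|\Phi-\wt\Phi\|^{1/4}.
\end{equation}
The second bound follows from the first by interpolation with $L^6$. Taking $z=i$, we see that $\bD_\Phi$ is continuous in the norm resolvent sense, uniformly for the $L^2$ distance on $\cC_0$. In particular the distance condition is stable, with $\delta/2$ in place of $\delta$, under perturbations of $\Phi$ which are small in $L^2$.

Let $\Gamma\subset\{|z|<1\}$ be a finite union of disjoint closed discs with real centers. Let $\gamma$ be holomorphic near $\Gamma$ and real on the real axis, and set $\gamma=0$ on $\bR\setminus\Gamma$. If $\partial\Gamma$ is at distance at least $\delta$ from the spectrum, then
\[
\gamma(\bD_\Phi)=-\frac1{2\pi i}\oint_{\partial\Gamma}\gamma(z)R_\Phi(z)\ud z .
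\]
We introduce the real trilinear form
\[
\cQ^\gamma_\Phi(\eta,X,Y)=\Big\la\frac1{2\pi i}\oint_{\partial\Gamma}\gamma(z)R_\Phi(z)\bM_\eta R_\Phi(z)X\ud z,\ Y\Big\ra ,
\]
which is the derivative of $\la\gamma(\bD_\Phi)X,Y\ra$ with respect to $\Phi$ in the direction $\eta$. It is symmetric in $X$ and $Y$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}[(i)]
\item The operator $\gamma(\bD_\Phi)$ is a Lipschitz function of $\Phi$ for the $L^2$ distance. We have $|\cQ^\gamma_\Phi(\eta,X,Y)|\lesssim\|\eta\|\,\|X\|\,\|Y\|$, and the norm of $\cQ^\gamma_\Phi-\cQ^\gamma_{\wt\Phi}$ is $O(\|\Phi-\wt\Phi\|^{1/4})$. The constants depend on $\gamma$ and $\delta$.
\item If $\Phi$ is a vortex solution, then $\cQ^\gamma_\Phi$ is jointly sequentially continuous for weak $L^2$ convergence of its three arguments.
\item If $\bD_\Phi X=sX$ and $\bD_\Phi Y=s'Y$, then $\cQ^\gamma_\Phi(\eta,X,Y)=\gamma[s,s']\la\bM_\eta X,Y\ra$. Here $\gamma[s,s']=(\gamma(s)-\gamma(s'))/(s-s')$ for $s\neq s'$, and $\gamma[s,s]$ is the derivative of $\gamma$ at $s$.
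\end{enumerate}
\end{lemma}

\begin{proof}
The integrand is the integral over $\bR^2$ of a trilinear expression in $\eta$, $R_\Phi(z)X$ and $R_\Phi(\bar z)Y$. Part (i) follows from \eqref{eq:res} and H\"older's inequality with exponents $2,4,4$. Part (iii) is the residue theorem.

For (ii), let $\Pi$ be the spectral projection associated with $\Gamma$. It has finite rank by Lemma~\ref{lem:spec}. Since $(1-\Pi)R_\Phi(z)$ is holomorphic on $\Gamma$, the form vanishes when both $X$ and $Y$ are in the range of $1-\Pi$. By symmetry we may therefore assume that $X$ is in the range of $\Pi$. Along a weakly convergent sequence, $R_\Phi(z)X$ then converges strongly in $L^4$, and $R_\Phi(\bar z)Y$ converges weakly in $H^1$. Multiplication by an $L^4$ function is compact from $H^1$ to $L^2$. Hence the product of these two factors converges strongly in $L^2$, and can be paired with the weakly convergent $\eta$. We conclude by dominated convergence in $z$.
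\end{proof}

The choice $\Gamma=\{|z|\leq c_0\}$ and $\gamma=1$ is admissible on all of $\cC_0$, and gives $\gamma(\bD_\Phi)=\bP_\Phi$. We denote the corresponding form by $\cQ^0_\Phi$. The reduced inverse
\[
\bG_\Phi=\bD_\Phi^{-1}(1-\bP_\Phi)=\frac1{2\pi i}\oint_{|z|=c_0}R_\Phi(z)\frac{\vd z}z
\]
is also bounded and Lipschitz on $\cC_0$, by \eqref{eq:res}.

\section{Estimates on the momentum}\label{sec:mod}

Let $\Phi_m$ satisfy the hypotheses of Theorem~\ref{thm:law}. We pass to the slow time, and set
\[
\wh\Phi_m(\tau)=\Phi_m(\tau/\eps_m),\qquad \psi_m=\wh\Phi_m',\qquad U_m=\big(\psi_m,\ i\eps_m^{-1}\cB(\wh\Phi_m)\big).
\]
An index $m$ on $\bD$, $\bP$, $P$, $\bG$, $\cQ$ or $Z$ means evaluation at $\wh\Phi_m(\tau)$. Equation \eqref{eq:dirac} and the conservation of energy become
\begin{equation}\label{eq:U}
U_m'=i\eps_m^{-1}\bD_mU_m+\mu Z_m,\qquad \tfrac12\|U_m\|^2+\mu V(\wh\Phi_m)=\text{const}.
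\end{equation}
Since $E_1\leq E_\lambda/\min(1,\lambda)$, it follows from \eqref{eq:bogom} and \eqref{eq:hyp} that $\|U_m\|\lesssim1$ at all times. In particular $\wh\Phi_m(\tau)\in\cC_0$ for large $m$.

\begin{definition}[Momentum]
We set $v_m(\tau)=P_m\psi_m(\tau)$, so that $(v_m,0)=\bP_mU_m$.
\end{definition}

\begin{lemma}\label{lem:mod}
The functions $v_m$ are bounded and uniformly Lipschitz with values in $L^2$. For all $Y\in\cH$,
\begin{gather}
\la(v_m',0),Y\ra=\cQ^0_m(\psi_m,U_m,Y)+\mu\la\bP_mZ_m,Y\ra,\label{eq:v'}\\
\Big\|\wh\Phi_m(\tau)-\wh\Phi_m(0)-\int_0^\tau v_m(\sigma)\ud\sigma\Big\|\lesssim\eps_m(1+\tau).\label{eq:pos}
\end{gather}
\end{lemma}

\begin{proof}
Differentiate $\bP_mU_m$, and use \eqref{eq:U} and $\bP_m\bD_m=0$. This gives \eqref{eq:v'}, whose right side is $O(\|Y\|)$ by Lemma~\ref{lem:Q}. Since $\bG_\Phi$ is Lipschitz, we also have
\[
(\bG_mU_m)'=i\eps_m^{-1}(1-\bP_m)U_m+O_{L^2}(1).
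\]
Integrating the first component in $\tau$ yields \eqref{eq:pos}.
\end{proof}

\begin{proposition}\label{prop:compact}
After extraction of a subsequence, there is a horizontal curve of vortex solutions $\Psi\in C^1([0,\infty);\cC)$, with $\Psi(0)=\Phi_*$, such that $\wh\Phi_m\to\Psi$ and $v_m\to v=\Psi'$ in $L^2$, locally uniformly in $\tau$. The function $v$ is Lipschitz with values in $L^2$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} (Construction of $\Psi$.) By Lemma~\ref{lem:mod}, we may assume that $v_m(\tau)\wto\wt v(\tau)$ for all $\tau$, with $\wt v$ bounded and Lipschitz. Consider the differential equation in $\cC$
\[
\Psi'=P_\Psi\wt v(\tau),\qquad\Psi(0)=\Phi_* .
\]
By \eqref{eq:ell}, for $|z|=c_0$ we have
\[
\|R_\Phi(z)\|_{L^2\to H^1}\lesssim1+\|\Phi-\Phi_*\|_{H^1},
\]
and the same bound holds for $P_\Phi$. By the resolvent identity, $P_\Phi:L^2\to H^1$ is a Lipschitz function of $\Phi$, for the $H^1$ distance, on bounded subsets of $\cC_0$. So there is a local solution. Along it $\cB(\Psi)$ is constant, because $\cD_\Psi P_\Psi=0$, and hence $\cB(\Psi)=0$. The linear growth bound makes the solution global.

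\textbf{Step 2.} (Convergence.) Let $v=P_\Psi\wt v$. Since $v_m=P_mv_m$,
\[
v_m-v=(P_m-P_\Psi)v_m+P_\Psi(v_m-\wt v).
\]
The last term is bounded, and tends to $0$ strongly for each $\tau$ because $P_\Psi$ has finite rank. The first is $O(\|\wh\Phi_m-\Psi\|)$. By \eqref{eq:pos}, on any bounded interval,
\[
\|\wh\Phi_m(\tau)-\Psi(\tau)\|\leq o(1)+C\int_0^\tau\|\wh\Phi_m(\sigma)-\Psi(\sigma)\|\ud\sigma .
\]
Gronwall's inequality gives the convergence of $\wh\Phi_m$. Then $v_m\to v$ for each $\tau$, and locally uniformly by equicontinuity. In particular $v=\wt v$.
\end{proof}

From now on $q(\tau)$ is the class of $\Psi(\tau)$, and $\bD(\tau)=\bD_{\Psi(\tau)}$.

\section{Averaging of the fast oscillations}\label{sec:average}

\subsection{The Young measure}
Let $\cK$ be a closed ball centered at $0$ in $\cH$ which contains all the $U_m(\tau)$. With the weak topology it is a compact metrizable space. After a further extraction, there is a measurable family of probability measures $\nu_\tau$ on $\cK$ such that
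\begin{equation}\label{eq:young}
\int_{\tau_1}^{\tau_2}F(\tau,U_m(\tau))\ud\tau\ \longrightarrow\ \int_{\tau_1}^{\tau_2}\bE_\tau F(\tau,U)\ud\tau
\end{equation}
for all $0\leq\tau_1<\tau_2$ and all continuous $F$ on $[\tau_1,\tau_2]\times\cK$. Here $\bE_\tau$ denotes integration in $U$ with respect to $\nu_\tau$.

\begin{lemma}\label{lem:inv}
For all $\tau,t\geq0$,
\begin{equation}\label{eq:local}
U_m(\tau+\eps_mt)-e^{it\bD(\tau)}U_m(\tau)\wto0\qquad\text{in }\cH .
\end{equation}
For almost every $\tau$, the measure $\nu_\tau$ is invariant under the group $e^{it\bD(\tau)}$, and is carried by the span of the eigenvectors of $\bD(\tau)$.
\end{lemma}

\begin{proof}
Let $Y$ be in the domain of $\bD(\tau)^2$, and set $Y(s)=e^{is\bD(\tau)}Y$. In a gauge where $\Psi(\tau)$ is smooth and bounded, this domain is $H^2$. Hence $\|Y(s)\|_\infty$ is bounded in $s$. By \eqref{eq:U}, for $0\leq s\leq t$,
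\[
\Big|\frac{\vd}{\vd s}\la U_m(\tau+\eps_ms),Y(s)\ra\Big|\lesssim\|\wh\Phi_m(\tau+\eps_ms)-\Psi(\tau)\|\,\|Y(s)\|_\infty+\eps_m\|Y\|\ \longrightarrow\ 0 .
\]
Such $Y$ are dense, and \eqref{eq:local} follows.

Let $F$ be continuous, with compact support in $\tau>0$. The function $F(\tau,e^{it\bD(\tau)}U)$ is also continuous, since $\bD(\tau)$ is continuous in the norm resolvent sense. By \eqref{eq:local} and dominated convergence, the integrals of $F(\tau,U_m(\tau+\eps_mt))$ and of $F(\tau,e^{it\bD(\tau)}U_m(\tau))$ have the same limit. The shift by $\eps_mt$ does not affect the first limit. Taking $t$ rational and $F$ in a countable dense set, we obtain the invariance of $\nu_\tau$ for almost every $\tau$.

For such $\tau$, consider the operator $X\mapsto\bE_\tau[(X,U)U]$, where $(\cdot,\cdot)$ is the complex inner product. It is non-negative and of trace class, and it commutes with $e^{it\bD(\tau)}$. Its eigenspaces with non-zero eigenvalue are finite-dimensional and invariant, so they are spanned by eigenvectors of $\bD(\tau)$. Almost every $U$ is orthogonal to its kernel. Finally, the span of the eigenvectors is closed, because $\bD(\tau)$ has finitely many distinct eigenvalues.
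\end{proof}

Three constraints pass to the limit. The first component $\psi$ of $U$ satisfies $P_{\Psi(\tau)}\psi=v(\tau)$, by Proposition~\ref{prop:compact}. The last scalar component of $U$ is purely imaginary, as it is for $U_m$. Lastly, $(\cD_{\Psi(\tau)}\psi)_2$ is real. Indeed, the Gauss law says that $\la\psi_m,\cD^*_{\wh\Phi_m}(0,i\theta)\ra=0$ for real test functions $\theta$, and $\cD^*_{\wh\Phi_m}(0,i\theta)$ converges strongly in $L^2$.

Write $\cD=\cD_{\Psi(\tau)}$. By Lemmas~\ref{lem:spec} and~\ref{lem:inv}, for almost every $\tau$ and $\nu_\tau$-almost every $U$,
\begin{equation}\label{eq:decomp}
U=U^0+\sum_{\omega\in\Lambda(q(\tau))}U^\omega,\qquad U^0=(v(\tau),0),\qquad U^\omega=(\cD^*u^\omega,\ i\chi^\omega).
\end{equation}
Here $u^\omega$ and $\chi^\omega$ belong to $\ker(\cD\cD^*-\omega^2)$. Their second components are real, because the spectral projections of $L_q$ preserve real functions. The flow $e^{it\bD(\tau)}$ fixes $U^0$, and acts on the other terms by the rotations
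\begin{equation}\label{eq:rot}
(u^\omega,\chi^\omega)\longmapsto\big(u^\omega\cos\omega t-\omega^{-1}\chi^\omega\sin\omega t,\ \ \chi^\omega\cos\omega t+\omega u^\omega\sin\omega t\big).
\end{equation}
By invariance, the expectation of a polynomial in $U$ equals that of its time average along the flow. For every bounded real bilinear form $b$ we therefore have
\begin{equation}\label{eq:avg}
\begin{gathered}
\bE_\tau U^\omega=0,\qquad \bE_\tau b(\chi^\omega,\chi^\omega)=\omega^2\,\bE_\tau b(u^\omega,u^\omega),\\
\bE_\tau b(u^\omega,u^{\omega'})=0\quad\text{if }\omega\neq\omega' .
\end{gathered}
\end{equation}

We define $g_j$ and $I_j(\tau)\geq0$ by diagonalizing a non-negative operator on each eigenspace of $L_{q(\tau)}$:
\begin{equation}\label{eq:Idef}
\omega\,\bE_\tau\big[u_2^\omega\otimes u_2^\omega\big]=\sum_{j\,:\,\omega_j=\omega}I_j(\tau)\,g_j\otimes g_j .
\end{equation}
Since $\|U^\omega\|^2=\omega^2\|u^\omega\|^2+\|\chi^\omega\|^2$, it follows from \eqref{eq:avg} that
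\begin{equation}\label{eq:modeen}
\tfrac12\bE_\tau\|U^\omega\|^2\geq\omega\sum_{j\,:\,\omega_j=\omega}I_j(\tau),\qquad\text{with equality if }\omega<1 .
\end{equation}

\subsection{The force}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The convergence \eqref{eq:conv} and the regularity of $q$ are given by Proposition~\ref{prop:compact}. Integrate \eqref{eq:v'} over an interval. By Lemma~\ref{lem:Q}~(i), we may replace $\cQ^0_m$ by $\cQ^0_{\Psi(\tau)}$ up to an error $o(1)$. By Lemma~\ref{lem:Q}~(ii), the resulting function of $(\tau,U)$ is continuous, so \eqref{eq:young} applies. Using a countable dense set of vectors $Y$, we find that for almost every $\tau$ and all $Y\in\cH$
\[
\la(v',0),Y\ra=\bE_\tau\cQ^0_{\Psi}(\psi,U,Y)+\mu\la\bP_\Psi Z(\Psi),Y\ra .
\]

Take $Y=(w,0)$ with $w\in\ker\cD$. The left side is $\la\nabla_\tau q',w\ra$, and the last term is $\mu\la W\phi,w_1\ra=-\mu\,\vd V(w)$. For the form $\cQ^0$, we have $\gamma[0,0]=0$, and $\gamma[s,0]=-1/s$ at every non-zero eigenvalue $s$. The second component of $\bG_\Psi U$ is $u=\sum_\omega u^\omega$. Lemma~\ref{lem:Q}~(iii) and \eqref{eq:sym} thus give
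\[
\cQ^0_\Psi(\psi,U,Y)=-\la\bM_\psi\bG_\Psi U,Y\ra=-\la u,M_\psi w\ra=-\la u,M_w\psi\ra .
\]
We insert $\psi=v+\cD^*u$. By \eqref{eq:avg}, \eqref{eq:HF} and \eqref{eq:Idef},
\[
\bE_\tau\la u,M_w\psi\ra=\sum_\omega\bE_\tau k_w(u^\omega)=\sum_j\frac{I_j}{\omega_j}\int g_j^2\,\Re(\bar\phi w_1)\ud x .
\]
This is \eqref{eq:law}.
\end{proof}

\subsection{The actions}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
We may assume that $\cT$ is compact.

\textbf{Step 1.} (An action for the full solution.) Let $\Gamma$ consist of the two discs with diameters $[\alpha_1,\alpha_2]$ and $[-\alpha_2,-\alpha_1]$. Let $\gamma(z)=1/z$ on the first and $\gamma(z)=-1/z$ on the second. For large $m$, the spectrum of $\bD_m$ stays at a fixed distance from $\partial\Gamma$ for $\tau\in\cT$. Set
\begin{equation}\label{eq:Im}
\cI_m(\tau)=\tfrac12\la\gamma(\bD_m)U_m,U_m\ra .
\end{equation}
The singular term in \eqref{eq:U} does not contribute to $\cI_m'$, because $\gamma(\bD_m)$ commutes with $\bD_m$. Hence
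\[
\cI_m'=\tfrac12\cQ^\gamma_m(\psi_m,U_m,U_m)+\mu\la\gamma(\bD_m)U_m,Z_m\ra ,
\]
and the functions $\cI_m$ are uniformly Lipschitz. The operator $\gamma(\bD(\tau))$ has finite rank. By \eqref{eq:young}, Lemma~\ref{lem:Q} and \eqref{eq:modeen}, the functions $\cI_m$ converge uniformly on $\cT$ to a Lipschitz function $\cI$ which satisfies, almost everywhere,
\begin{equation}\label{eq:I'}
\cI(\tau)=\sum_{\alpha_1<\omega_j<\alpha_2}I_j(\tau),\qquad \cI'(\tau)=\tfrac12\bE_\tau\cQ(\psi,U,U).
\end{equation}
Here $\cQ=\cQ^\gamma_{\Psi(\tau)}$. The term containing $\mu$ has disappeared because $\bE_\tau U^\omega=0$.

\textbf{Step 2.} (The resonant terms.) Expand $\cQ(\psi,U,U)$ using \eqref{eq:decomp}, and denote by $\psi^\omega$ the first component of $U^\omega$. We obtain the terms $\cQ(\psi^{\omega''},U^\omega,U^{\omega'})$ with $\omega,\omega',\omega''\in\Lambda(q(\tau))\cup\{0\}$. By Lemma~\ref{lem:Q}~(iii), such a term vanishes unless $\omega$ or $\omega'$ lies in $(\alpha_1,\alpha_2)$.

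Along the flow \eqref{eq:rot}, the term is a trigonometric polynomial with frequencies $\pm\omega\pm\omega'\pm\omega''$. Its expectation vanishes unless one of these frequencies is zero. By the non-resonance assumption, this requires that one of $\omega,\omega',\omega''$ be zero and that the other two be equal. Therefore
\begin{equation}\label{eq:two}
\cI'=\sum_{\alpha_1<\omega<\alpha_2}\bE_\tau\Big[\tfrac12\cQ(v,U^\omega,U^\omega)+\cQ(\psi^\omega,U^\omega,U^0)\Big].
\end{equation}

\textbf{Step 3.} (Cancellation.) Fix $\omega$, and omit it from $u^\omega$ and $\chi^\omega$. Write $U^\omega=X_++X_-$ with $\bD X_\pm=\pm\omega X_\pm$, so that
\[
\omega(X_+-X_-)=\bD U^\omega=(i\cD^*\chi,\ \omega^2u).
\]
The divided differences that we need are
\[
\gamma[\pm\omega,\pm\omega]=\mp\omega^{-2},\qquad\gamma[\omega,-\omega]=0,\qquad\gamma[\pm\omega,0]=\pm\omega^{-2}.
\]
The operator $\bM_v$ is symmetric, and $\bM_vU^\omega=(iM_v^*\chi,M_v\cD^*u)$. Hence, by \eqref{eq:HF},
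\[
\cQ(v,U^\omega,U^\omega)=-\omega^{-3}\la\bM_vU^\omega,\bD U^\omega\ra=-\omega^{-3}\big(k_v(\chi)+\omega^2k_v(u)\big).
\]
By \eqref{eq:avg}, the first term in \eqref{eq:two} has expectation $-\omega^{-1}\bE_\tau k_v(u)$. For the second term, \eqref{eq:sym} and \eqref{eq:HF} give
\[
\cQ(\psi^\omega,U^\omega,U^0)=\omega^{-3}\la\bM_{\psi^\omega}\bD U^\omega,U^0\ra=\omega^{-1}\la u,M_{\psi^\omega}v\ra=\omega^{-1}\la u,M_v\cD^*u\ra=\omega^{-1}k_v(u).
\]
The two contributions cancel, so $\cI'=0$ almost everywhere.
\end{proof}

\begin{remark}\label{rem:initial}
Since the convergence in Step 1 is uniform, the constant in Theorem~\ref{thm:action} equals $\lim_m\cI_m(0)$ when $0\in\cT$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
Near a time at which $\omega_j(q(\tau))<1$, this frequency is the only one in some interval $[\alpha_1,\alpha_2]\subset(0,1)$, and it lies in the interior. By Theorem~\ref{thm:action}, $I_j$ is locally constant there. Equation \eqref{eq:wall} follows from \eqref{eq:law} and \eqref{eq:domega}.
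\end{proof}

\section{Escape of the radiation}\label{sec:rad}

\subsection{Scattering by a static vortex solution}
Let $\bD_*=\bD_{\Phi_*}$, and let $\cH_c$ be the orthogonal complement of its eigenvectors. Let $\bD_0$ be the operator associated with the vacuum $\Phi=(1,0)$. It has constant coefficients and satisfies $\bD_0^2=1-\Delta$.

Let $\zeta:\bR^2\to[0,1]$ be smooth, equal to $0$ near the zeros of $\phi_*$ and to $1$ outside a disc. Writing $e^{i\vartheta}=\phi_*/|\phi_*|$, define
\[
\bJ=\zeta\operatorname{diag}(e^{i\vartheta},1,e^{i\vartheta},1),\qquad \bV=\bD_*\bJ-\bJ\bD_0 .
\]
The functions $|\phi_*|-1$ and $A_*-\nabla\vartheta$ decay exponentially. So $\bV$ is the multiplication by a bounded, exponentially decaying matrix.

Let $\mathcal S$ be the dense set of $F\in\cH$ whose Fourier transform is in $C_c^\infty(\bR^2\setminus\{0\})$, and write $F(t)=e^{it\bD_0}F$. By stationary phase, for each $F\in\mathcal S$ there is $c>0$ such that
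\begin{equation}\label{eq:free}
\|F(t)\|_\infty\lesssim_F(1+|t|)^{-1},\qquad \sup_{|x|\leq c|t|}|F(t,x)|\lesssim_F(1+|t|)^{-3}.
\end{equation}
The next lemma is a standard fact of short-range scattering theory \cite{Enss,RS}. Because of the factor $\bJ$ we include a proof, by a double Duhamel argument in the style of \cite{Tao}.

\begin{lemma}\label{lem:wave}
The strong limit $\Omega=\lim_{t\to\infty}e^{-it\bD_*}\bJ e^{it\bD_0}$ exists, and is an isometry of $\cH$ onto $\cH_c$.
\end{lemma}

\begin{proof}
For $F\in\mathcal S$, the norm $\|\bV F(t)\|$ is integrable and $\|\bJ F(t)\|\to\|F\|$, by \eqref{eq:free}. So $\Omega$ exists and is an isometry. It intertwines the two groups, hence its range is a closed invariant subspace of $\cH_c$.

Let $X\in\cH_c$ be orthogonal to the range. We show that $X=0$. The spectral measure of $X$ is carried by $\{|s|>1\}$. After applying a spectral projection, we may thus assume that $X=\kappa(\bD_*)X$ for a real $\kappa\in C_c^\infty(\{|s|>1\})$. Set
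\[
X(t)=e^{it\bD_*}X,\qquad Y(t)=\kappa(\bD_0)\bJ^*X(t),\qquad \ell(t)=\|(1+|x|)^{-1}X(t)\| .
\]
By the RAGE theorem \cite{RS}, $\|KX(t)\|\to0$ in Ces\`aro mean for every compact operator $K$. This applies to $(1+|x|)^{-1}\kappa(\bD_*)$, so $\ell(t)\to0$ in Ces\`aro mean. It also applies to $\kappa(\bD_0)\bJ^*-\bJ^*\kappa(\bD_*)$, which is compact by the resolvent identity and the Stone--Weierstrass theorem. Since $1-\bJ\bJ^*$ has compact support, we get $\|Y(t)\|\to\|X\|$ in Ces\`aro mean.

On the other hand, $(\partial_t-i\bD_0)Y=i\kappa(\bD_0)\bV^*X$. The orthogonality assumption gives $e^{-it\bD_0}Y(t)\wto0$ as $t\to\infty$. Therefore
\begin{align*}
Y(t)&=-i\int_t^\infty e^{i(t-s)\bD_0}\kappa(\bD_0)\bV^*X(s)\ud s\\
&=e^{it\bD_0}Y(0)+i\int_0^te^{i(t-s')\bD_0}\kappa(\bD_0)\bV^*X(s')\ud s',
\end{align*}
where the first integral converges weakly. The convolution kernel of $e^{it\bD_0}\kappa(\bD_0)^2$ satisfies \eqref{eq:free}, so it is $O((1+|t|)^{-3}(1+|x|)^3)$. We take the product of the two expressions for $Y(t)$, and use the decay of $\bV$:
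\[
\|Y(t)\|^2\leq\la e^{-it\bD_0}Y(t),Y(0)\ra+C\|X\|\int_0^t\int_t^\infty\frac{\ell(s')}{(1+s-s')^3}\ud s\ud s' .
\]
The first term tends to $0$. The second is bounded by the convolution of $\ell$ with an integrable function, so it tends to $0$ in Ces\`aro mean. Hence $X=0$.
\end{proof}

\subsection{The energy which remains near the vortices}
Assume now \eqref{eq:data}. Let $\eps_m\to0$ be a sequence along which Sections~\ref{sec:mod} and~\ref{sec:average} apply to $\Phi_m=\Phi_{\eps_m}$. Then $U_m(0)\to U_*=(\dot\eta,i\beta)$ strongly in $\cH$. Let $U_*^c$ be the projection of $U_*$ on $\cH_c$.

\begin{proposition}\label{prop:budget}
For almost every $\tau>0$,
\begin{equation}\label{eq:budget}
\tfrac12\bE_\tau\|U\|^2+\mu V(q(\tau))\leq\tfrac12\|U_*-U_*^c\|^2+\mu V(q_*).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} (Comparison with free waves.) Fix $F\in\mathcal S$ and $\tau>0$, and set $t_m=\tau/\eps_m$. We claim that
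\begin{equation}\label{eq:cook}
\lim_{m\to\infty}\la U_m(\tau),\bJ F(t_m)\ra=\la U_*,\Omega F\ra .
\end{equation}
By \eqref{eq:U}, with $U_m$, $\wh\Phi_m$ and $Z_m$ evaluated at $\eps_mt$,
\begin{equation}\label{eq:cook'}
\frac{\vd}{\vd t}\la U_m,\bJ F(t)\ra=-\la U_m,i\bV F(t)\ra-\la U_m,i\bM_{\wh\Phi_m-\Phi_*}\bJ F(t)\ra+\mu\eps_m\la Z_m,\bJ F(t)\ra .
\end{equation}

Consider the second term for $0\leq t\leq t_m$. By \eqref{eq:pos} and \eqref{eq:data},
\[
\wh\Phi_m(\eps_mt)-\Phi_*=\eps_mt\,\bar v_m(t)+O_{L^2}(\eps_m),
\]
where $\bar v_m(t)$ is the mean of $v_m$ over $[0,\eps_mt]$. Since $v_m\to v$ uniformly on $[0,\tau]$, all these means lie in a fixed compact subset of $L^2$. By \eqref{eq:free}, the function $t|F(t)|$ is bounded and tends to $0$ locally uniformly as $t\to\infty$. It follows that
\[
\|\bM_{\wh\Phi_m-\Phi_*}\bJ F(t)\|\leq\eps_m\,\varrho(t),
\]
where $\varrho$ is bounded, is independent of $m$, and tends to $0$ as $t\to\infty$.

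The third term in \eqref{eq:cook'} obeys a bound of the same form, because the $Z_m$ lie in a compact subset of $\cH$ and $\bJ F(t)\wto0$. The integrals of these two terms over $[0,t_m]$ therefore tend to $0$.

In the first term, $U_m(\eps_mt)\wto e^{it\bD_*}U_*$ by \eqref{eq:local}, and $\|\bV F(t)\|$ is integrable. By dominated convergence, the limit in \eqref{eq:cook} equals
\[
\la U_*,\bJ F\ra-\int_0^\infty\la e^{it\bD_*}U_*,i\bV F(t)\ra\ud t=\lim_{t\to\infty}\la e^{it\bD_*}U_*,\bJ F(t)\ra=\la U_*,\Omega F\ra .
\]

\textbf{Step 2.} (Energy balance.) Let $\Pi$ be an orthogonal projection of finite rank on $\cH$. Since $\Pi\bJ F(t_m)\to0$, we may replace $U_m(\tau)$ by $(1-\Pi)U_m(\tau)$ in \eqref{eq:cook}. By Lemma~\ref{lem:wave}, we can take $\Omega F$ arbitrarily close to $U_*^c$. As $\|\bJ F(t_m)\|\leq\|F\|=\|\Omega F\|$, we obtain
\[
\liminf_{m\to\infty}\|(1-\Pi)U_m(\tau)\|\geq\|U_*^c\| .
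\]
The conservation law in \eqref{eq:U} and the continuity of $V$ now give, for every $\tau>0$,
\[
\limsup_{m\to\infty}\tfrac12\|\Pi U_m(\tau)\|^2+\mu V(q(\tau))\leq\tfrac12\|U_*\|^2-\tfrac12\|U_*^c\|^2+\mu V(q_*).
\]
The function $\|\Pi U\|^2$ is continuous on $\cK$. We integrate over an arbitrary interval, and apply \eqref{eq:young} and Fatou's lemma. Letting $\Pi$ increase to the identity along a sequence gives \eqref{eq:budget}.
\end{proof}

\section{Proof of the convergence theorem and applications}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
We have $L_q=-\Delta+1-2W$, where $0\leq2W\leq1$ and $\int2W=4\pi N\leq12\pi$. Let $r_0=2\sqrt3$, the radius of the disc of area $12\pi$. If $g^*$ is the symmetric decreasing rearrangement of $g\in H^1$, then
\[
\int2Wg^2\ud x\leq\int_{|x|<r_0}(g^*)^2\ud x,\qquad\|\nabla g^*\|\leq\|\nabla g\|,\qquad \|g^*\|=\|g\|.
\]
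So $\omega_1^2$ is at least the lowest eigenvalue of $L^\sharp=-\Delta+\mathbf 1_{\{|x|>r_0\}}$. Let $J_0$ and $J_1$ be the Bessel functions, and define the continuous radial function
\[
\theta(r)=J_0(r/2)\quad(r\leq r_0),\qquad \theta(r)=J_0(\sqrt3)\,e^{-\frac{\sqrt3}2(r-r_0)}\quad(r\geq r_0).
\]
It is positive, since the first zero of $J_0$ exceeds $2$. The distribution $(L^\sharp-\frac14)\theta$ vanishes for $r<r_0$, and equals $\frac{\sqrt3}{2r}\theta>0$ for $r>r_0$. On the circle $r=r_0$ it has density $\frac12(\sqrt3J_0(\sqrt3)-J_1(\sqrt3))$. This density is positive, because the alternating series give
\[
J_0(\sqrt3)\geq1-\tfrac34+\tfrac9{64}-\tfrac3{256}=\tfrac{97}{256},\qquad
J_1(\sqrt3)\leq\tfrac{\sqrt3}2\big(1-\tfrac38+\tfrac3{64}\big)=\sqrt3\cdot\tfrac{86}{256}.
\]
Pairing with the positive ground state of $L^\sharp$ shows that its eigenvalue exceeds $\frac14$. Thus $\Lambda(q)\subset(\frac12,1]$. Sums of two frequencies then exceed $1$, and differences are less than $\frac12$, so no frequency is resonant.
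\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Take any sequence $\eps_m\to0$. By \eqref{eq:bogom} and \eqref{eq:data}, it satisfies \eqref{eq:hyp}. Let $\wt q$ be the limit curve along a subsequence. It suffices to prove that $\wt q=q$ on $[0,T]$, since horizontal lifts are unique.

By Proposition~\ref{prop:compact}, $\wt q(0)=q_*$ and $v(0)=P_{\Phi_*}\dot\eta$. Let $[0,T')$, with $0<T'\leq\infty$, be the maximal interval on which every mode $j\in S$ is regular at $\wt q(\tau)$.

\textbf{Step 1.} (The excited modes.) The function $\dot\beta_2$ is real, by the Gauss law. By Lemma~\ref{lem:spec}, the unit vectors $(\omega_j^{-1}\cD_*^*(0,g_j),0)$ and $(0,(0,g_j))$, taken over all the shape modes, form an orthonormal basis of the sum of the eigenspaces of $\bD_*$ with eigenvalues in $(-1,1)\setminus\{0\}$. The squared components of $U_*$ on the two vectors with index $j$ add up to $2\omega_j(q_*)I_j^*$. With \eqref{eq:thr}, this gives
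\begin{equation}\label{eq:pp}
\tfrac12\|U_*-U_*^c\|^2=\tfrac12\|v(0)\|^2+\sum_{j\in S}I_j^*\omega_j(q_*).
\end{equation}
It also shows that $\cI_m(0)\to I_j^*$ in \eqref{eq:Im}, if the interval $(\alpha_1,\alpha_2)$ isolates $\omega_j(q_*)$ with $j\in S$. Apply Theorem~\ref{thm:action} locally in time, together with Remark~\ref{rem:initial}. We obtain $I_j(\tau)=I_j^*$ for all $j\in S$ and almost every $\tau<T'$.

\textbf{Step 2.} (The other modes.) For $\tau<T'$, set
\[
\mathcal E(\tau)=\tfrac12\|v(\tau)\|^2+\mu V(\wt q(\tau))+\sum_{j\in S}I_j^*\omega_j(\wt q(\tau)),\qquad
\mathcal R(\tau)=\sum_{j\notin S}I_j(\tau)\,\omega_j(\wt q(\tau))\geq0 .
\]
By \eqref{eq:modeen}, \eqref{eq:budget} and \eqref{eq:pp}, we have $\mathcal R(\tau)\leq\mathcal E(0)-\mathcal E(\tau)$ almost everywhere.

Now take $w=v$ in \eqref{eq:law}. By \eqref{eq:domega}, the terms with $j\in S$ cancel in $\mathcal E'$. In the other terms, $\omega_j\geq2c_0$ by \eqref{eq:gap}, and $\int g_j^2|v_1|\ud x\leq\|g_j\|_4^2\|v\|\lesssim1$. Hence $|\mathcal E'|\lesssim\mathcal R$. The non-negative Lipschitz function $\mathcal E(0)-\mathcal E(\tau)$ thus vanishes identically, by Gronwall's inequality. So $\mathcal R=0$ almost everywhere.

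\textbf{Step 3.} (Conclusion.) On $[0,T')$, equation \eqref{eq:law} reduces to \eqref{eq:ode}. By uniqueness for this differential equation, $\wt q=q$ on $[0,\min(T,T'))$. If $T'\leq T$, then $\wt q(T')=q(T')$ by continuity. The modes in $S$ are regular at that point, which contradicts the maximality of $T'$. Hence $T'>T$.

If $S=\emptyset$, then $T'=\infty$. The same is true if $N\leq3$ and $S=\{1\}$, by Proposition~\ref{prop:half}. In both cases $\wt q$ is a global solution of \eqref{eq:ode}.
\end{proof}

For the last application, let $\omega_\infty$ denote the value of $\omega_1$ for a single vortex.

\begin{lemma}\label{lem:well}
For $N=2$ we have $\omega_1(q)<\omega_\infty$ for all $q$, and $\omega_1(q)\to\omega_\infty$ as $|z_1-z_2|\to\infty$.
\end{lemma}

\begin{proof}
Write $|\phi|^2=e^y$ for the two-vortex solution, and $e^{y_1}$, $e^{y_2}$ for the single vortices at $z_1$, $z_2$. Each exponent tends to $0$ at infinity and solves Taubes' equation $\Delta y=e^y-1+4\pi\sum_k\delta_{z_k}$, with its own zeros \cite{JT}. The smooth function $\wt y=y-y_1-y_2$ therefore satisfies
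\[
\Delta\wt y=e^{y_1+y_2}(e^{\wt y}-1)+(1-e^{y_1})(1-e^{y_2}).
\]
The right side is positive wherever $\wt y>0$, so $\wt y\leq0$ by the maximum principle. Thus $e^y\leq e^{y_1+y_2}<e^{y_1}$ away from $z_1$, which gives $\omega_1(q)<\omega_\infty$.

Since $\int(1-e^y)=8\pi$ and $\int(1-e^{y_k})=4\pi$, we have
\[
\|e^y-e^{y_1+y_2}\|_1=\int(1-e^{y_1})(1-e^{y_2})\ud x\ \longrightarrow\ 0\qquad\text{as }|z_1-z_2|\to\infty .
\]
So the bounded function $e^y-(e^{y_1}+e^{y_2}-1)$ tends to $0$ in $L^1$, hence in $L^2$, hence as a quadratic form on $H^1$. The lowest eigenvalue of $-\Delta+e^{y_1}+e^{y_2}-1$ is at least $\omega_\infty^2-o(1)$, by the IMS localization formula with cut-offs at the scale $|z_1-z_2|$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounce}]
The maps $z\mapsto-z$ and $z\mapsto\bar z$ induce isometries of $\cM_2$ which preserve $\omega_1$. Their common fixed set is the line $\{z^2-c:c\in\bR\}$. A solution of \eqref{eq:ode} with $S=\{1\}$ which starts tangent to this line therefore stays on it. On the line, $\omega_1(c)$ is smooth. It is also even, by invariance under $z\mapsto iz$.

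By Lemma~\ref{lem:well} and Sard's theorem, the function $\omega_1(c)$ has a regular value $e_0$ such that
\[
\max_{|c|\leq d^2}\omega_1(c)<e_0<\omega_\infty .
\]
The component of $\{\omega_1<e_0\}$ containing $0$ is then a bounded interval $(-c_1,c_1)$, with $c_1>d^2$ and $\frac{\vd\omega_1}{\vd c}(\pm c_1)\neq0$.

Choose $w\in\ker\cD_*$ tangent to the line, with $\frac12\|w\|^2=e_0-\omega_1(0)$, and set
\[
\eta=0,\qquad\dot\eta=w+\sqrt{2/\omega_1(0)}\ \cD_*^*(0,g_1).
\]
Then $\beta=0$ and $\dot\beta=\sqrt2\,\omega_1(0)^{3/2}(0,g_1)$. So the data $(\Phi_*,\eps\dot\eta)$ satisfy the Gauss law and \eqref{eq:thr}, with $S=\{1\}$ and $I_1^*=1$. Equation \eqref{eq:ode} describes a particle on a line, with energy $e_0$ in the potential $\omega_1$. Its coordinate $c(\tau)$ oscillates periodically between $-c_1$ and $c_1$, and passes through $0$ with non-zero speed. The conclusion follows from Theorem~\ref{thm:conv}.
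\end{proof}

\end{document}
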